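\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcounter{props}[section]
\newcommand{\thm}[1]{\stepcounter{props}\par\bigskip\noindent
  \textbf{\thesection.\theprops. #1:}\ }
\newcommand{\pf}[1]{\par\medskip\noindent\textbf{#1}\ }
\newcommand{\QED}{\hfill Q.E.D.\par\medskip}
\newcommand{\N}{\mathbf N}
\newcommand{\R}{\mathbf R}
\newcommand{\cc}{\mathfrak c}

\begin{document}

\begin{center}
{\large\bf A BANACH SPACE WHICH IS NOT W.C.G.\\[4pt]
AND HAS W.C.G. SECOND DUAL}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
{\bf ABSTRACT:} {\em We construct a Banach space $X$ which is not weakly
compactly generated although $X^{**}$ is Hilbert generated. The quotient
$X^{**}/X$ can be made isomorphic to a Hilbert space. Alternatively, for
any $p>2$, the space $X$ can be made of type $2$ and cotype $p$. Thus the
heredity problem for W.C.G. spaces has a negative answer even for a space
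lying in its own second dual, and even for spaces that do not contain
$\ell^1_n$ uniformly.}
\end{quote}

\bigskip\noindent
{\bf INTRODUCTION}\quad
This paper concerns the heredity problem for weakly compactly generated
(W.C.G.) Banach spaces. Our starting point is an old question (see the
surveys [Z] and [G-M-Z]): must $X$ be W.C.G. if $X^{**}$ is W.C.G.? Such
a space $X$ is a subspace of a W.C.G. space. Moreover it does not contain
$\ell^1(\N)$, because $\ell^1(\N)^{**}$ contains $\ell^1(\cc)$, which embeds in
no W.C.G. space.

The first subspace of a W.C.G. space that is not W.C.G. was found by
Rosenthal [R]. Argyros [A, Theorem 3.10] obtained one that does not contain
$\ell^1(\N)$, by means of a James tree norm on a family of trees due to
Reznichenko. The strongest result in this direction known to us is that of
Argyros and Mercourakis [A-M]. They gave a W.C.G. space $Y$, with $Y^{**}$
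W.C.G. and not containing $\ell^1(\N)$, and a subspace $X$ of $Y$ which is
not W.C.G., with $Y/X$ reflexive. In their example $X^{**}$ is not W.C.G.,
so it leaves the question open. On the positive side, a subspace $X$ of a
W.C.G. space is W.C.G. if $X^*$ is W.C.G. [J-L], more generally if $X$ is
Asplund [F], and also if $X^{**}/X$ is separable [V].

We answer the question in the negative, in Z.F.C. Recall that a space is
{\bf Hilbert generated} if some operator from a Hilbert space has dense
range in it; such a space is W.C.G. Our main result, Theorem 3.1, gives for
every $2\le p<\infty$ a space $X$ which is not W.C.G., such that $X^{**}$
and all further duals of even order are Hilbert generated and $X^{**}/X$
is isomorphic to $\ell^p(\cc)$. For $p>2$ the space $X$ has type $2$ and
cotype $p$. The examples of [A] and [A-M] are thereby strengthened in two
ways. The W.C.G. superspace is $X^{**}$ itself, and the absence of
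$\ell^1(\N)$ is improved to type $2$ and cotype $2+\varepsilon$, which is
best possible.

The first section contains the combinatorics. We present a version of
Reznichenko's trees and a variant of the partition lemma of [A], in which
each colour is tied to one tree.

In the second section we attach a Banach space to every tree. In place of
the James norm we use real interpolation, following Pisier and Xu [P-X].
The second dual has the form that Lindenstrauss and Stegall [L-S] found for
the James tree space. The type and cotype are deduced from the theorem of
Pisier and Xu.

The third section contains the example. As in [A], the trees are combined
with decreasing weights. The new idea is to let the coordinates take values
in a separable space $E$ with $E^{**}/E$ infinite dimensional, and to let
the $n$-th tree act through a single functional $g_n\in E^*$. The $g_n$ are
chosen so that $E^{**}$ is generated by vectors on which only one $g_n$ is
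non zero, whereas $(g_n(u))_n$ is unbounded for every non zero $u\in E$.
Consequently $X^{**}$ can be generated one tree at a time, while every
generating subset of $X$ is affected by all the trees together.

All spaces are real, operators are linear and bounded, and $\cc=2^\omega$.

\section{Reznichenko families of trees}

In this paper a {\bf tree} is a partially ordered set $T$ in which the
strict predecessors of each point form a finite chain. There may be many
minimal points. The $k$-th {\bf level}, $k\ge0$, consists of the points
with exactly $k$ strict predecessors; it is an antichain. An {\bf initial
segment} is a downward closed chain, possibly empty. A {\bf branch} is an
infinite initial segment, and $B(T)$ is the set of branches. A branch has
one point on each level, and two different branches have finite
intersection.

\thm{Definition}
A sequence of trees $T_n=(\Gamma,\le_n)$, $n=1,2,\ldots$, on the same set
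$\Gamma$ is a {\bf Reznichenko family} if it has the following two
properties.
\begin{itemize}
\item[(a)] For $n\ne m$, every chain of $T_n$ is an antichain of $T_m$.
\item[(b)] Suppose that $s_n$ is a finite initial segment of $T_n$ for each
$n$, and that the $s_n$ are pairwise disjoint. Then there are uncountably
many $\gamma\in\Gamma$ such that $\{\alpha:\alpha<_n\gamma\}=s_n$ for all $n$.
\end{itemize}

The next construction is Reznichenko's, as presented in [A], with minor
changes.

\thm{Proposition}
{\em There is a Reznichenko family on a set of cardinality $\cc$.}

\pf{Proof.}
Let $\Gamma=\omega_1\times\cc$. We define the orders on $\xi\times\cc$ by
recursion on $\xi\le\omega_1$, taking unions at limit stages. Suppose they
are defined on $\xi\times\cc$, where $\xi<\omega_1$. Let $\Sigma_\xi$ be the
set of all pairwise disjoint sequences $(s_n)$, where $s_n$ is a finite
initial segment of $(\xi\times\cc,\le_n)$. This set is non empty and has
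cardinality at most $\cc$. List it, with repetitions if necessary, as
$\{(s^t_n)_n:t<\cc\}$. Declare $s_n^t$ to be the set of strict
$\le_n$-predecessors of $(\xi,t)$. The old points receive no new
predecessors, so we again have trees.

If two different points are comparable in some $T_n$, the smaller one has
the smaller first coordinate. If they were comparable in both $T_n$ and
$T_m$, the smaller one would therefore lie in some $s^t_n\cap s^t_m$, which
is empty. This proves (a). A sequence $(s_n)$ as in (b) has countable union,
so it belongs to $\Sigma_\xi$ for all sufficiently large $\xi<\omega_1$.
This proves (b).\QED

The following is a variant of [A, Lemma 1.7]. It will be essential that
the colour of the branch is the index of the tree that contains it.

\thm{Lemma}
{\em Let $(T_n)$ be a Reznichenko family on $\Gamma$, let
$(\Gamma_d)_{d\in D}$ be a partition of $\Gamma$ into countable sets, and
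let $\nu:\Gamma\to\N$ be any function. Then there are $n\in\N$ and a branch
$b$ of $T_n$ such that $\nu(\gamma)=n$ for all $\gamma\in b$, and $b$ meets
each $\Gamma_d$ in at most one point.}

\pf{Proof.}
Call a set {\em thin} if it meets each $\Gamma_d$ in at most one point, and
suppose that the lemma fails. We choose sets $s_1,s_2,\ldots$ recursively.
Given $s_1,\ldots,s_{n-1}$, let $\mathcal P_n$ be the family of all thin
finite initial segments of $T_n$ that are disjoint from
$s_1\cup\cdots\cup s_{n-1}$. It contains the empty set. There is
$s_n\in\mathcal P_n$ such that
\[
s_n\cup\{\gamma\}\notin\mathcal P_n\quad\text{whenever }
\gamma\notin s_n\text{ and }\nu(\gamma)=n. \tag{1}
\]
Otherwise we could start from the empty set and add points of colour $n$
indefinitely, obtaining a thin branch of $T_n$ on which $\nu=n$.

The sets $s_n$ are pairwise disjoint, and the union of those $\Gamma_d$
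that meet $\bigcup_ns_n$ is countable. By Definition 1.1(b) there is a point
$\gamma$ outside this union whose set of strict $\le_n$-predecessors is
$s_n$ for every $n$. Then $s_n\cup\{\gamma\}\in\mathcal P_n$ for every $n$.
For $n=\nu(\gamma)$ this contradicts (1).\QED

\section{Interpolation spaces on trees}

From now on $2\le p<\infty$ is fixed and $\theta=1-1/p$. The letter $C$
denotes constants that depend only on $p$.

Let $A_0\subset A_1$ be Banach spaces, the inclusion having norm at most
$1$. For $x\in A_1$ and $t>0$ put
\[
K(t,x)=\inf\{\|a\|_{A_0}+t\|x-a\|_{A_1}:a\in A_0\}.
\]
The real interpolation space $(A_0,A_1)_{\theta,p}$ is the Banach space of
all $x\in A_1$ with
\[
\|x\|=\Big(\sum_{k=0}^\infty\big(2^{-k\theta}K(2^k,x)\big)^p\Big)^{1/p}<\infty .
\]
We have $\|x\|_{A_1}\le\|x\|$, and $\|x\|\le C\|x\|_{A_0}$ for $x\in A_0$.
We use three standard facts [B-L, Chapters 3 and 5].
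\begin{itemize}
\item[(I1)] $A_0$ is dense in $(A_0,A_1)_{\theta,p}$.
\item[(I2)] An operator that has norm at most $M$ from $A_0$ to $A_0'$ and
from $A_1$ to $A_1'$ has norm at most $M$ between the interpolation spaces.
\item[(I3)] The norm of $(\ell^1_m,\ell^\infty_m)_{\theta,p}$ is
$C$-equivalent to the norm of $\ell^p_m$, for every $m$.
\end{itemize}
Let $v_1$ be the space of sequences $f=(f(j))_{j\ge0}$ with
$\|f\|_{v_1}=|f(0)|+\sum_{j\ge1}|f(j)-f(j-1)|<\infty$. The following theorem
of Pisier and Xu [P-X, Theorem 1.1] is needed only for the statements about
type and cotype.
\begin{itemize}
\item[(PX)] For $2<p<\infty$ the space $(v_1,\ell^\infty)_{\theta,p}$ has
type $2$ and cotype $p$.
\end{itemize}

\thm{Definition}
Let $T$ be a tree. For $x\in\ell^1(T)$ and an initial segment $s$ put
\[
s^*(x)=\sum_{\gamma\in s}x(\gamma),\qquad |x|_T=\sup_s|s^*(x)|.
\]
Let $A(T)$ be the completion of $\ell^1(T)$ in the norm $|\cdot|_T$. The
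{\bf tree space} of $T$ is $V(T)=(\ell^1(T),A(T))_{\theta,p}$.

\medskip
By (I1) the unit vectors $e_\gamma$, $\gamma\in T$, span a dense subspace of
$V(T)$. They satisfy $1\le\|e_\gamma\|\le C$. Each $s^*$ extends to a
functional of norm at most $1$ on $V(T)$. The coordinate functional
$e_\gamma^*$ is a difference of two of these, and we write
$x(\gamma)=e^*_\gamma(x)$.

Let $F\subset T$ be downward closed. Restriction to $F$ and extension by
zero from $F$ are contractions for both norms of the couple. By (I2), $V(F)$
is isometrically the closed span of $\{e_\gamma:\gamma\in F\}$ in $V(T)$, and
restriction to $F$ is a contractive projection onto it. We write $P_k$ for
the restriction to the levels $0,\ldots,k-1$. Then $P_kx\to x$ for all
$x\in V(T)$. Hence for each branch $b$
\[
b^*(x)=\sum_{\gamma\in b}x(\gamma)\qquad(x\in V(T)), \tag{2}
\]
the series being summed in the order of $b$.

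The purpose of this section is the following theorem.

\thm{Theorem}
{\em Let $T$ be a tree and $V=V(T)$.
\begin{itemize}
\item[(i)] If $H$ is a finite antichain, then
$\|\sum_{\gamma\in H}a_\gamma e_\gamma\|\le C(\sum|a_\gamma|^p)^{1/p}$.
\item[(ii)] For each branch $b$ the sequence $(e_\gamma)_{\gamma\in b}$ has
a $w^*$-limit $e_b$ in $V^{**}$. The family $(e_b)_{b\in B(T)}$ is
$C$-equivalent to the unit vector basis of $\ell^p(B(T))$.
\item[(iii)] $V^{**}=V\oplus\overline{\rm span}\{e_b:b\in B(T)\}$, and the
projection onto $V$ is contractive.
\item[(iv)] If $p>2$, then $V$ has type $2$ and cotype $p$, with constants
that depend only on $p$.
\end{itemize}}

We prepare the proof with two lemmas. The first is a known property of real
interpolation, and its proof is the diagonal argument of [D-F-J-P].

\thm{Lemma}
{\em Let $V=(A_0,A_1)_{\theta,p}$, and let $j:A_0\to V$ and $i:V\to A_1$ be
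the inclusions. Then $i^{**}$ is one-to-one and $j^{**}$ has norm dense range.}

\pf{Proof.}
Let $\widehat A_0=(ij)^{**}(A_0^{**})\subset A_1^{**}$, with the quotient norm
from $A_0^{**}$. Let $\widehat K$ be the $K$-functional of the couple
$(\widehat A_0,A_1^{**})$.

The function $K(t,\cdot)$ is an equivalent norm on $A_1$. It is the quotient
norm for the map $(a,r)\mapsto a+r$ defined on
$A_0\oplus_1(A_1,t\|\cdot\|_{A_1})$. The second adjoint of a metric quotient
map is a metric quotient map. Hence the bidual norm of $K(t,\cdot)$ is
$\widehat K(t,\cdot)$.

The map $x\mapsto(ix,ix,\ldots)$ is an isometry of $V$ into the $\ell^p$-sum
of the spaces $(A_1,2^{-k\theta}K(2^k,\cdot))$, $k\ge0$. Its second adjoint
$\xi\mapsto(i^{**}\xi,i^{**}\xi,\ldots)$ is again an isometry, so
\[
\|\xi\|^p=\sum_{k=0}^\infty\big(2^{-k\theta}\widehat K(2^k,i^{**}\xi)\big)^p
\qquad(\xi\in V^{**}).
\]
Thus $i^{**}$ is an isometry of $V^{**}$ into
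$(\widehat A_0,A_1^{**})_{\theta,p}$. It carries $j^{**}(A_0^{**})$ onto
$\widehat A_0$, which is dense in that space by (I1). Both assertions
follow.\QED

The second lemma transfers a finite tree to the line by walking around it.

\thm{Lemma}
{\em If $F$ is a finite tree, then $V(F)$ is $8$-isomorphic to a subspace of
$(v_1,\ell^\infty)_{\theta,p}$.}

\pf{Proof.}
Let $m=\#F$. Adjoin a least element $o$ to $F$, and join each point of $F$
by an edge to its immediate predecessor. Any two points $\alpha,\beta$ now
have a greatest lower bound $\alpha\wedge\beta$. Let
$w_0=o,w_1,\ldots,w_{2m}=o$ be a depth first walk, which crosses every edge
exactly twice. Put $w_j=o$ for $j>2m$. For $\gamma\in F$ let
$F_\gamma=\{\alpha:\alpha\ge\gamma\}$. The times at which the walk is in
$F_\gamma$ form an interval.

For $x\in\R^F$ define
\[
S_x(o)=0,\qquad S_x(\gamma)=\sum_{\alpha\in F,\ \alpha\le\gamma}x(\alpha),
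\qquad Rx=(S_x(w_j))_{j\ge0}.
\]
Then $\|Rx\|_{v_1}=2\|x\|_1$ and $\|Rx\|_\infty=|x|_F$, so
$K(t,Rx)\le2K(t,x)$. It remains to prove that $K(t,x)\le4K(t,Rx)$. Fix
$x$, $t$ and $f\in v_1$, and put $\varepsilon=\|Rx-f\|_\infty$. We shall show
\[
K(t,x)\le\|f\|_{v_1}+4t\varepsilon. \tag{3}
\]
For $\mu\in\R^F$ write $\mu(F_\gamma)=\sum_{\alpha\in F_\gamma}\mu(\alpha)$.

\medskip
{\em Claim. If $\mu\in\R^F$ has $N$ non zero coordinates and
$|\mu(F_\gamma)|\le1$ for all $\gamma\in F$, then}
\[
\sum_{\alpha\in F}\mu(\alpha)S_x(\alpha)\le\|f\|_{v_1}+4N\varepsilon .
\]

Let $G$ be the smallest set that contains $o$ and the support of $\mu$ and
is closed under $\wedge$. Put $G'=G\setminus\{o\}$. Adding a point to a
$\wedge$-closed subset of a tree creates at most one further meet, so
$\#G'\le2N$. For $\gamma\in G'$ let $\gamma^-$ be the largest point of $G$
strictly below $\gamma$. For $\alpha\in G$ the number $S_x(\alpha)$ is the sum
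of the differences $S_x(\gamma)-S_x(\gamma^-)$ over all $\gamma\in G'$ with
$\gamma\le\alpha$. Therefore
\[
\sum_\alpha\mu(\alpha)S_x(\alpha)
=\sum_{\gamma\in G'}\mu(F_\gamma)\big(S_x(\gamma)-S_x(\gamma^-)\big)
\le\sum_{\gamma\in G'}|S_x(\gamma)-S_x(\gamma^-)|.
\]
Let $r(\gamma)$ be the time of the first visit to $\gamma$, and let
$l(\gamma)$ be the time of the last visit to $\gamma^-$ before $r(\gamma)$.
Strictly between these times the walk stays in $F_\beta\setminus F_\gamma$,
where $\beta$ is the immediate successor of $\gamma^-$ with $\beta\le\gamma$.
This set does not meet $G$. Indeed, if $\alpha\in G\cap F_\beta$, then
$\alpha\wedge\gamma\in G$ and $\gamma^-<\alpha\wedge\gamma\le\gamma$, so
$\alpha\wedge\gamma=\gamma$ and $\alpha\in F_\gamma$.

Thus $l(\gamma)$ and $r(\gamma)$ are consecutive among the times of visits to
$G$. Since the $r(\gamma)$ are distinct, the intervals
$[l(\gamma),r(\gamma)]$ do not overlap. The last sum is therefore at most
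\[
\sum_{\gamma\in G'}\big(|f(r(\gamma))-f(l(\gamma))|+2\varepsilon\big)
\le\|f\|_{v_1}+4N\varepsilon ,
\]
and the claim is proved.

\medskip
By the Hahn--Banach theorem there is a linear functional $\varphi$ on $\R^F$
such that $\varphi(x)=K(t,x)$ and
$|\varphi(y)|\le K(t,y)\le\min(\|y\|_1,t|y|_F)$ for all $y$. The map
$y\mapsto(S_y(\alpha))_{\alpha\in F}$ is an isometry of $A(F)$ onto
$\ell^\infty(F)$. So there is $\mu\in\R^F$ with
\[
\varphi(y)=\sum_\alpha\mu(\alpha)S_y(\alpha),\qquad\|\mu\|_1\le t,\qquad
|\mu(F_\gamma)|=|\varphi(e_\gamma)|\le1 .
\]
We round $\mu$ by the usual device of a random shift. List $F$ as
$\alpha_1,\ldots,\alpha_m$ in the order of first visits; each $F_\gamma$ is
an interval of this list. Let $M_k=\sum_{i\le k}\mu(\alpha_i)$, $M_0=0$. For
$0\le\tau<1$ put
\[
\mu_\tau(\alpha_k)=\lfloor M_k+\tau\rfloor-\lfloor M_{k-1}+\tau\rfloor .
\]
Since $\int_0^1\lfloor a+\tau\rfloor\,d\tau=a$, we have
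$\int_0^1\mu_\tau\,d\tau=\mu$. Each $\mu_\tau(\alpha)$ is zero or has the sign
of $\mu(\alpha)$, so $\int_0^1\|\mu_\tau\|_1\,d\tau=\|\mu\|_1\le t$. If
$|a-a'|\le1$ then $|\lfloor a\rfloor-\lfloor a'\rfloor|\le1$; hence
$|\mu_\tau(F_\gamma)|\le1$ for all $\gamma$. Finally, $\mu_\tau$ is integer
valued, so it has at most $\|\mu_\tau\|_1$ non zero coordinates. Applying
the claim to $\mu_\tau$ and integrating in $\tau$ gives (3).\QED

\pf{Proof of Theorem 2.2.}
(i) An initial segment contains at most one point of $H$. So the map
$(a_\gamma)\mapsto\sum a_\gamma e_\gamma$ is a contraction from $\ell^1(H)$ to
$\ell^1(T)$ and from $\ell^\infty(H)$ to $A(T)$. Apply (I2) and (I3).

\medskip
(ii) Let $b=\{\gamma_0<\gamma_1<\cdots\}$. For an initial segment $s$, the
number $s^*(e_{\gamma_k}-e_{\gamma_{k+1}})$ equals $1$ for at most one $k$ and
is $0$ for all other $k$. Hence
$|\sum_{k\le m}\pm(e_{\gamma_k}-e_{\gamma_{k+1}})|_T\le1$ for all $m$ and all
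signs, and $(e_{\gamma_k})$ is weakly Cauchy in $A(T)$. The sequence is
bounded in $V$. By the first assertion of Lemma 2.3 it has only one
$w^*$-cluster point in $V^{**}$, and so it converges.

Let $b_1,\ldots,b_m$ be distinct branches, and choose $k$ so that they are
pairwise disjoint from level $k$ on. Apply (i) to their points on level
$l\ge k$ and let $l\to\infty$. This gives
$\|\sum a_ie_{b_i}\|\le C(\sum|a_i|^p)^{1/p}$. For the converse consider
\[
Ux=\big(b_i^*(x-P_kx)\big)_{i\le m}.
\]
This operator has norm at most $1$ from $\ell^1(T)$ to $\ell^1_m$ and at most
$2$ from $A(T)$ to $\ell^\infty_m$. So it has norm at most $C$ from $V$ to
$\ell^p_m$. Since $U^{**}e_{b_i}$ is the $i$-th unit vector, the lower
estimate follows.

\medskip
(iii) Let $L$ be the $w^*$-closure of $\{e_\gamma:\gamma\in T\}$ in $V^{**}$.
We first show that
\[
L\subset\{e_\gamma:\gamma\in T\}\cup\{e_b:b\in B(T)\}\cup\{0\}. \tag{4}
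\]
For $f\in V^*$ and $\varepsilon>0$ let
$T(f,\varepsilon)=\{\gamma:|f(e_\gamma)|>\varepsilon\}$. By (i) the antichains
in this set have bounded cardinality. Take one of largest cardinality, $H$.
Every point of $T(f,\varepsilon)$ is comparable with some $\alpha\in H$. The
points of $T(f,\varepsilon)$ comparable with a given $\alpha\in H$ form a
chain, since two incomparable ones would lie above $\alpha$ and could
replace it in $H$. So $T(f,\varepsilon)$ is covered by finitely many initial
segments.

Every point of $L$ is the limit of $(e_\gamma)$ along an ultrafilter
$\mathcal U$ on $T$. If $\mathcal U$ is principal, the limit is some
$e_\gamma$. If it is not principal and contains a branch $b$, the limit is
$e_b$. In the remaining case $\mathcal U$ contains no initial segment, hence
no set $T(f,\varepsilon)$, and the limit is $0$. This proves (4).

The functional $e_\gamma^*$ equals $1$ at $e_\gamma$ and vanishes on the rest
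of $L$. The functional $b^*$ equals $1$ at $e_b$ and vanishes at $e_{b'}$ for
$b'\ne b$. So the compact space $L$ is scattered. By [Ru], every functional
on $C(L)$ is an absolutely convergent sum of multiples of point evaluations.

Let $j:\ell^1(T)\to V$ be the inclusion and let
$\eta\in\ell^1(T)^{**}=\ell^\infty(T)^*$. Write the functional
$h\mapsto\eta((h(e_\gamma))_{\gamma\in T})$ on $C(L)$ as
$h\mapsto\sum_{\xi\in L}a_\xi h(\xi)$, with $\sum|a_\xi|<\infty$. Taking
$h(\xi)=\xi(f)$ for $f\in V^*$, we get $j^{**}\eta=\sum a_\xi\xi$. By Lemma
2.3 and (4), the subspace $V+{\rm span}\{e_b\}$ is norm dense in $V^{**}$.

Finally $P_k^{**}e_b=0$ for all $k$ and $b$. For $x\in V$ and
$\xi\in{\rm span}\{e_b\}$ this gives
\[
\|x\|=\lim_k\|P_k^{**}(x+\xi)\|\le\|x+\xi\|.
\]
So the sum of $V$ and $\overline{\rm span}\{e_b\}$ is direct and closed, and
(iii) follows.

\medskip
(iv) The subspaces $V(F)$, with $F\subset T$ finite and downward closed,
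form a directed family whose union is dense in $V$. Apply Lemma 2.4 and
(PX).\QED

\section{Spaces with W.C.G. second dual}

We can now state the main result.

\thm{Theorem}
{\em For every $2\le p<\infty$ there is a Banach space $X$ of density $\cc$
with the following properties.
\begin{itemize}
\item[(i)] $X$ is not W.C.G.
\item[(ii)] $X^{**}$ is Hilbert generated, and so is every higher dual of
even order.
\item[(iii)] $X^{**}/X$ is isomorphic to $\ell^p(\cc)$.
\item[(iv)] If $p>2$, then $X$ has type $2$ and cotype $p$.
\end{itemize}}

Two lemmas precede the construction. The first provides the functionals
that distinguish $X$ from $X^{**}$. It uses the failure of quasi-reflexivity
in the spirit of the work of Davis and Lindenstrauss on total non norming
subspaces [D-L].

\thm{Lemma}
{\em Let $E$ be a Banach space such that $E^{**}$ is separable and $E^{**}/E$
is infinite dimensional. There are $z_n\in E^{**}$ and $g_n\in E^*$,
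$n\in\N$, such that
\begin{itemize}
\item[(i)] $z_n(g_m)=\delta_{nm}$, and ${\rm span}\{z_n\}$ is norm dense in
$E^{**}$;
\item[(ii)] $\sup_n|g_n(u)|=\infty$ for every non zero $u\in E$.
\end{itemize}}

\pf{Proof.}
The sum of $E$ and a finite dimensional subspace is a proper subspace of
$E^{**}$, so it has empty interior. We can therefore choose a norm dense
sequence $(w_i)$ in $E^{**}$ which is linearly independent modulo $E$. Let
$(h_i)$ be norm dense in $E^*$.

We apply Markushevich's biorthogonalization procedure. Suppose $z_m,g_m$ are
defined for $m<n$. If $n$ is odd, let $w$ be the first $w_i$ outside
${\rm span}\{z_m:m<n\}$ and put
\[
z_n=w-\sum_{m<n}w(g_m)z_m,\qquad g_n=h-\sum_{m<n}z_m(h)g_m,
\]
where $h\in{\rm span}\{h_i\}$ is chosen with $z_n(h)=1$. If $n$ is even, use
the same formulas, taking for $h$ the first $h_i$ outside
${\rm span}\{g_m:m<n\}$ and then choosing $w\in{\rm span}\{w_i\}$ with
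$w(g_n)=1$. We obtain a biorthogonal system with
${\rm span}\{z_n\}={\rm span}\{w_i\}$ and
${\rm span}\{g_n\}={\rm span}\{h_i\}$. In particular (i) holds.

Let $q:E^{**}\to E^{**}/E$ be the quotient map. The vectors $qz_n$ are
linearly independent, so the numbers
\[
d_n=\min\Big\{\Big\|\sum_{i\le n}a_i\,qz_i\Big\|:\max_{i\le n}|a_i|=1\Big\}
\]
are positive and non increasing. For $n=1,2,\ldots$ in turn, multiply
$z_{n+1}$ by a small positive number and divide $g_{n+1}$ by the same
number, so as to obtain $\|z_{n+1}\|\le2^{-n-1}d_n$. This preserves (i), and
now $\sum_{i>n}\|z_i\|\le2^{-n}d_n$.

Let $u\in E$, and suppose that the numbers $a_n=g_n(u)$ satisfy $|a_n|\le M$.
The series $\sum a_nz_n$ converges in $E^{**}$. Its sum agrees with $u$ on
every $g_n$, so it equals $u$. Since $qu=0$,
\[
d_n\max_{i\le n}|a_i|\le\Big\|\sum_{i\le n}a_i\,qz_i\Big\|
=\Big\|\sum_{i>n}a_i\,qz_i\Big\|\le M2^{-n}d_n
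\]
for all $n$. Thus all $a_i$ vanish and $u=0$.\QED

The second lemma will identify $X^{**}$. For a closed subspace $X$ of $Z$ we
regard $X^{**}$ as the subspace $X^{\perp\perp}$ of $Z^{**}$, that is, as the
$w^*$-closure of $X$.

\thm{Lemma}
{\em Let $X$ be a closed subspace of $Z$, and let $Y$ be a norm closed
subspace with $X\subset Y\subset X^{**}$. If $Y+Z$ is norm dense in $Z^{**}$,
then $Y=X^{**}$ and $X^{**}/X$ is isomorphic to $Z^{**}/Z$.}

\pf{Proof.}
Let $\xi\in X^{**}$ and $z\in Z$. Since $\xi$ vanishes on $X^\perp$,
\[
{\rm dist}(z,X)=\sup\{f(z):f\in X^\perp,\ \|f\|\le1\}\le\|z-\xi\|.
\]
This gives the familiar inequality ${\rm dist}(\xi,X)\le2\,{\rm dist}(\xi,Z)$.
So the natural map $X^{**}/X\to Z^{**}/Z$ is an isomorphic embedding. The
image of $Y/X$ is closed and dense, hence it is all of $Z^{**}/Z$. Both
conclusions follow.\QED

We fix the ingredients of the example. Let $T_0$ be the tree formed by
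countably infinitely many mutually incomparable copies of $\N$, and let
$E=V(T_0)$. By Theorem 2.2, $E^{**}$ is separable and $E^{**}/E$ is isomorphic
to $\ell^p(\N)$. Let $(z_n,g_n)$ be given by Lemma 3.2, and put
$c_n=2^{-n}/\|g_n\|$. Let $(T_n)_{n\ge1}$ be a Reznichenko family on a set
$\Gamma$ of cardinality $\cc$, and put $V_n=V(T_n)$. Finally let
\[
Z=\big(\ell^p(\Gamma,E)\oplus V_1\oplus V_2\oplus\cdots\big)_p .
\]
We write the elements of $Z$ as $x=(x_0,x_1,x_2,\ldots)$. We denote by
$u\otimes e_\gamma$ the function on $\Gamma$ which equals $u$ at $\gamma$ and
$0$ elsewhere.

\thm{Definition}
For $\gamma\in\Gamma$ let $J_\gamma:E\to Z$ be the operator
\[
J_\gamma u=\big(u\otimes e_\gamma,\ c_1g_1(u)e_\gamma,\ c_2g_2(u)e_\gamma,\
\ldots\big).
\]
The space $X$ is the closed linear span of
$\bigcup_{\gamma\in\Gamma}J_\gamma(E)$ in $Z$.

\medskip
We have $\|u\|\le\|J_\gamma u\|\le C\|u\|$. By linearity and continuity,
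\[
x_n(\gamma)=c_n\,g_n(x_0(\gamma))\qquad(x\in X,\ n\ge1,\ \gamma\in\Gamma).
\tag{5}
\]

\pf{Proof of Theorem 3.1.}

\pf{(a) Density, type and cotype.}
The space $X$ is generated by $\cc$ separable subspaces. For a fixed unit
vector $u$ the vectors $J_\gamma u$ are at distance at least $1$ from each
other. So $X$ has density $\cc$.

Let $p>2$. By Theorem 2.2(iv), $Z$ is an $\ell^p$-sum of spaces that have
type $2$ and cotype $p$ with uniform constants. By the inequalities of
Kahane and Minkowski such a sum has type $2$ and cotype $p$. The same then
holds for its subspace $X$.

\pf{(b) The second dual of $X$.}
We have
\[
Z^{**}=\big(\ell^p(\Gamma,E^{**})\oplus V_1^{**}\oplus V_2^{**}\oplus\cdots\big)_p .
\]
For $z\in E^{**}$ the vector
\[
J_\gamma^{**}z=\big(z\otimes e_\gamma,\ c_1z(g_1)e_\gamma,\ c_2z(g_2)e_\gamma,\
\ldots\big) \tag{6}
\]
belongs to $X^{**}$, by Goldstine's theorem. For a branch $b$ of $T_n$, let
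$e_{n,b}\in Z^{**}$ be the vector whose $n$-th coordinate is $e_b$ and whose
other coordinates are $0$.

We claim that $e_{n,b}\in X^{**}$. Choose $u\in E$ with $c_ng_n(u)=1$, and
consider the bounded sequence $(J_\gamma u)_{\gamma\in b}$ in $X$. Its $n$-th
coordinate is $e_\gamma$, which tends to $e_b$ in the $w^*$-topology. Its
$0$-th coordinate $u\otimes e_\gamma$ is weakly null. For $m\ge1$, $m\ne n$,
the set $b$ is an antichain of $T_m$, so the $m$-th coordinate is weakly
null by Theorem 2.2(i). The functionals with finitely many non zero
coordinates are dense in $Z^*$. Hence $J_\gamma u\to e_{n,b}$ in the
$w^*$-topology, and the claim follows.

Let $Y\subset X^{**}$ be the norm closed span of the vectors
\[
J_\gamma^{**}z_n\quad(\gamma\in\Gamma,\ n\ge1)\qquad\text{and}\qquad
e_{n,b}\quad(n\ge1,\ b\in B(T_n)). \tag{7}
\]
By Lemma 3.2(i), $Y$ contains $J_\gamma^{**}(E^{**})$ for every $\gamma$. In
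particular $X\subset Y$. By (6) the vector
$J_\gamma^{**}z-(z\otimes e_\gamma,0,0,\ldots)$ lies in $Z$. So $Y+Z$ contains
$(z\otimes e_\gamma,0,0,\ldots)$ for all $z\in E^{**}$ and $\gamma\in\Gamma$. By
Theorem 2.2(iii) it also contains every summand $V_n^{**}$. Hence $Y+Z$ is
dense in $Z^{**}$.

Lemma 3.3 now shows that the vectors (7) span a dense subspace of $X^{**}$,
and that
\[
X^{**}/X\cong Z^{**}/Z=
\big(\ell^p(\Gamma,E^{**}/E)\oplus V_1^{**}/V_1\oplus V_2^{**}/V_2\oplus\cdots\big)_p .
\]
By Theorem 2.2, $V_n^{**}/V_n$ is $C$-isomorphic to $\ell^p(B(T_n))$. Since
$\#B(T_n)\le\cc=\#\Gamma$, the last space is isomorphic to $\ell^p(\cc)$.

\pf{(c) The even duals of $X$ are Hilbert generated.}
By (6) and biorthogonality, $J_\gamma^{**}z_n$ has only two non zero
coordinates: $z_n\otimes e_\gamma$ in place $0$ and $c_ne_\gamma$ in place $n$.
Let $\gamma$ range over a finite subset of the $k$-th level of $T_n$.
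Theorem 2.2(i) gives
\[
\Big\|\sum_\gamma a_\gamma J_\gamma^{**}z_n\Big\|
\le(\|z_n\|+Cc_n)\Big(\sum_\gamma|a_\gamma|^p\Big)^{1/p}
\le(\|z_n\|+Cc_n)\Big(\sum_\gamma a_\gamma^2\Big)^{1/2}.
\]
Likewise, for each $n$, Theorem 2.2(ii) gives
$\|\sum_ba_be_{n,b}\|\le C(\sum_ba_b^2)^{1/2}$.

Thus there are countably many operators $U_i:H_i\to X^{**}$, defined on
Hilbert spaces, whose ranges together contain all the vectors (7). We may
assume $\|U_i\|\le2^{-i}$. Then $(h_i)\mapsto\sum_iU_ih_i$ is an operator from
the Hilbert space $(\bigoplus_iH_i)_2$ with dense range in $X^{**}$.

Next, $X^{***}$ is the direct sum of $X^*$ and the annihilator of $X$, and
this annihilator is $(X^{**}/X)^*$. By (b) the fourth dual of $X$ is
isomorphic to $X^{**}\oplus\ell^p(\cc)$. By induction so is every higher dual
of even order. Since $p\ge2$, this space is Hilbert generated.

\pf{(d) $X$ is not W.C.G.}
The argument follows the scheme of [A, Theorem 3.6], with Lemma 3.2(ii) as
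the additional ingredient. Suppose that $X$ is W.C.G. By the theorem of Amir
and Lindenstrauss [A-L] there is a one-to-one $w^*$-to-weak continuous
operator from $X^*$ into some $c_0(I)$. Its coordinates are given by vectors
of $X$. These form a set $\Delta\subset X$ with dense linear span such that
\[
\{y\in\Delta:|f(y)|\ge\varepsilon\}\text{ is finite for all }f\in X^*
\text{ and }\varepsilon>0. \tag{8}
\]

For $y\in\Delta$ let ${\rm supp}\,y=\{\gamma:y_0(\gamma)\ne0\}$, a countable
set. Each $\gamma$ belongs to ${\rm supp}\,y$ for at least one $y\in\Delta$,
because $x\mapsto x_0(\gamma)$ is a non zero operator on $X$. It does so for
only countably many $y\in\Delta$. Indeed, the $g_n$ separate the points of
$E$, and (8) applies to each functional $x\mapsto g_n(x_0(\gamma))$.

Join two points of $\Gamma$ if they lie in the support of the same
$y\in\Delta$. In this graph every vertex has countably many neighbours. So
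the connected components $(\Gamma_d)_{d\in D}$ are countable. The support of
each $y\in\Delta$ is contained in one component.

For each $\gamma$ choose $y^\gamma\in\Delta$ with $y_0^\gamma(\gamma)\ne0$. As
$y_0^\gamma(\gamma)$ is a non zero vector of $E$, Lemma 3.2(ii) provides
$\nu(\gamma)\in\N$ with
\[
|g_{\nu(\gamma)}(y^\gamma_0(\gamma))|\ge1 .
\]
By Lemma 1.3 there are $n$ and a branch $b$ of $T_n$ such that $\nu=n$ on $b$
and $b$ meets each $\Gamma_d$ at most once. Define $f\in X^*$ by
$f(x)=c_n^{-1}b^*(x_n)$. By (2) and (5),
\[
f(x)=\sum_{\alpha\in b}g_n(x_0(\alpha))\qquad(x\in X).
\]
For $\gamma\in b$ we have $b\cap{\rm supp}\,y^\gamma=\{\gamma\}$. Hence the
vectors $y^\gamma$, $\gamma\in b$, are distinct, and
\[
|f(y^\gamma)|=|g_n(y_0^\gamma(\gamma))|\ge1\qquad(\gamma\in b).
\]
Since $b$ is infinite, this contradicts (8).\QED

\thm{Corollary}
{\em There is a Hilbert generated space $Y$, with $Y^{**}$ Hilbert generated
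and not containing $\ell^1(\N)$, and a subspace $X$ of $Y$ such that $X$ is
not W.C.G., $X^{**}$ is W.C.G., and $Y/X$ is isomorphic to a Hilbert space.
For every $p>2$ there is also a Hilbert generated space of type $2$ and
cotype $p$ with a subspace that is not W.C.G.}

\pf{Proof.}
Take $Y=X^{**}$, where $X$ is given by Theorem 3.1. For the first assertion
use $p=2$. The space $Y^{**}$ does not contain $\ell^1(\N)$, because its second
dual is W.C.G. For the second assertion use $p>2$, and recall that type and
cotype pass from $X$ to $X^{**}$ by local reflexivity.\QED

A space is {\bf Asplund generated} if some operator from an Asplund space
has dense range in it.

\thm{Corollary}
{\em There is a Banach space which is not Asplund generated and whose second
dual is Asplund generated.}

\pf{Proof.}
Let $X$ be given by Theorem 3.1. It is a subspace of a W.C.G. space, so its
dual ball is Corson compact. An Asplund generated space with Corson compact
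dual ball is W.C.G. [O-S-V]. Hence $X$ is not Asplund generated, while
$X^{**}$ is even Hilbert generated.\QED

\thm{Remarks}
The following observations show to what extent Theorem 3.1 is sharp.

(a) Part (iv) cannot hold with $p=2$. A space of type $2$ and cotype $2$ is
isomorphic to a Hilbert space [K].

(b) In part (ii) no dual of odd order can be W.C.G. Otherwise its
complemented subspace $X^*$ would be W.C.G., and then so would $X$, by [J-L].

(c) In part (iii) the quotient cannot be separable. Otherwise $X$ would be
the direct sum of a reflexive space and a separable space [V].

(d) A subspace of a W.C.G. space is W.C.G. if its density is less than the
bounding number $\mathfrak b$. See [Av], where this is traced to work of
Mercourakis. So the density $\cc$ is the least possible when
$\mathfrak b=\cc$, for instance under Martin's Axiom. We do not know whether
Z.F.C. provides a space of density $\mathfrak b$ which is not W.C.G. and has
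W.C.G. second dual.

\bigskip
\begin{center}{\bf REFERENCES}\end{center}
\small
\begin{description}
\itemsep=0pt
\item[{[A-L]}] {\sc D. Amir} and {\sc J. Lindenstrauss,} {\em The structure of
weakly compact sets in Banach spaces,} Ann. of Math. 88 (1968) 35--46.
\item[{[A]}] {\sc S. A. Argyros,} {\em Weakly Lindel\"of determined Banach
spaces not containing $\ell^1(\N)$,} preprint, arXiv (1992).
\item[{[A-M]}] {\sc S. A. Argyros} and {\sc S. Mercourakis,} {\em Examples
concerning heredity problems of WCG Banach spaces,} Proc. Amer. Math. Soc.
133 (2005) 773--785.
\item[{[Av]}] {\sc A. Avil\'es,} {\em Radon--Nikod\'ym compact spaces of low
weight and Banach spaces,} Studia Math. 166 (2005) 71--82; arXiv:1012.5512.
\item[{[B-L]}] {\sc J. Bergh} and {\sc J. L\"ofstr\"om,} {\em Interpolation
spaces. An introduction,} Springer (1976).
\item[{[D-F-J-P]}] {\sc W. J. Davis, T. Figiel, W. B. Johnson} and
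{\sc A. Pe\l czy\'nski,} {\em Factoring weakly compact operators,} J. Funct.
Anal. 17 (1974) 311--327.
\item[{[D-L]}] {\sc W. J. Davis} and {\sc J. Lindenstrauss,} {\em On total
nonnorming subspaces,} Proc. Amer. Math. Soc. 31 (1972) 109--111.
\item[{[F]}] {\sc M. Fabian,} {\em Each weakly countably determined Asplund
space admits a Fr\'echet differentiable norm,} Bull. Austral. Math. Soc. 36
(1987) 367--374.
\item[{[G-M-Z]}] {\sc A. J. Guirao, V. Montesinos} and {\sc V. Zizler,}
{\em Open problems in the geometry and analysis of Banach spaces,} Springer
(2016).
\item[{[J-L]}] {\sc W. B. Johnson} and {\sc J. Lindenstrauss,} {\em Some
remarks on weakly compactly generated Banach spaces,} Israel J. Math. 17
(1974) 219--230.
\item[{[K]}] {\sc S. Kwapie\'n,} {\em Isomorphic characterizations of inner
product spaces by orthogonal series with vector valued coefficients,} Studia
Math. 44 (1972) 583--595.
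\item[{[L-S]}] {\sc J. Lindenstrauss} and {\sc C. Stegall,} {\em Examples of
separable spaces which do not contain $\ell_1$ and whose duals are
non-separable,} Studia Math. 54 (1975) 81--105.
\item[{[O-S-V]}] {\sc J. Orihuela, W. Schachermayer} and {\sc M. Valdivia,}
{\em Every Radon--Nikod\'ym Corson compact space is Eberlein compact,} Studia
Math. 98 (1991) 157--174.
\item[{[P-X]}] {\sc G. Pisier} and {\sc Q. Xu,} {\em Random series in the real
interpolation spaces between the spaces $v_p$,} Lecture Notes in Math. 1267,
Springer (1987) 185--209.
\item[{[R]}] {\sc H. P. Rosenthal,} {\em The heredity problem for weakly
compactly generated Banach spaces,} Compositio Math. 28 (1974) 83--111.
\item[{[Ru]}] {\sc W. Rudin,} {\em Continuous functions on compact spaces
without perfect subsets,} Proc. Amer. Math. Soc. 8 (1957) 39--42.
\item[{[V]}] {\sc M. Valdivia,} {\em On a class of Banach spaces,} Studia Math.
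60 (1977) 11--13.
\item[{[Z]}] {\sc V. Zizler,} {\em Nonseparable Banach spaces,} Handbook of the
geometry of Banach spaces, Vol. 2, North-Holland (2003) 1743--1816.
\end{description}

\end{document}
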